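\documentclass[12pt, a4paper, abstracton]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bcd}{\operatorname{bcd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\ssum}{\sideset{}{^{\pm}}\sum_{\nu}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem*{prob*}{Dimension Problem}
\numberwithin{equation}{section}

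\begin{document}

\title{Kan--Thurston groups and\\ bounded-cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, for every $n\ge 2$, a countable group whose real bounded cohomology is the cohomology of the $n$-sphere. This determines all values of the bounded-cohomological dimension. To our knowledge no group with a finite, non-zero value was known.

More generally, we realize the cohomology algebra of every two-stage Sullivan algebra, for instance that of any simply connected compact homogeneous space, as the bounded and the ordinary cohomology of one group.

Passing to central extensions, we obtain groups whose bounded cohomology is non-trivial, finite-dimensional and exact in all positive degrees.
\end{abstract}

\tableofcontents

\section{Introduction}

Kan and Thurston \cite{KT} proved that for every connected CW-complex $K$ there are a group $\Gamma$ and a map $B\Gamma\to K$ inducing an isomorphism
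\[H^\ast(K;\IR)\cong H^\ast(\Gamma;\IR).\]
Very little of this kind is known for the bounded cohomology $H_b^\ast(\Gamma)$, which we always take with trivial real coefficients. The difficulty is already visible for the bounded-cohomological dimension
\[\bcd(\Gamma):=\sup\{n\colon H^n_b(\Gamma)\neq 0\}\]
studied by L\"oh \cite{Loeh}.

\begin{prob*}
Is there a group with $0<\bcd(\Gamma)<\infty$? If so, which values occur?
\end{prob*}

Many groups are known to have $\bcd=0$, and many to have $\bcd=\infty$. As far as we know, no other value has been shown to occur. The earlier results are listed in Remark~\ref{rem:known}.

We solve the problem by proving a Kan--Thurston theorem for bounded cohomology. By a \emph{two-stage Sullivan algebra} we mean a free graded-commutative differential algebra over $\IQ$ of the form
\begin{equation}\label{eq:A}
A=\Lambda(u_i,w_j),\qquad du_i=0,\qquad dw_j=P_j(u),
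\end{equation}
with finitely many generators, all of degree at least $2$, where each $P_j$ is a polynomial in the $u_i$.

\begin{thmA*}
Let $A$ be a two-stage Sullivan algebra. Every countable group embeds into a countable group $\Gamma$ whose comparison map is bijective and for which
\[H^\ast_b(\Gamma)\cong H^\ast(\Gamma;\IR)\cong H^\ast(A)\otimes\IR\]
as graded algebras. In particular, this realizes the real cohomology of
\begin{itemize}
\item the spheres $S^n$ for $n\ge 2$,
\item the projective spaces $\IC P^k$ for $1\le k\le\infty$,
\item all simply connected homogeneous spaces of compact Lie groups, and
\item finite products of these spaces.
\end{itemize}
\end{thmA*}

\begin{cor*}
The values of $\bcd$ on countable groups are exactly $0,2,3,4,\ldots$ and $\infty$.
\end{cor*}

The method has a parallel in the counter-examples to the Burghelea conjecture of Engel and Marcinkowski \cite[Section 5.1]{EM}. Following Burghelea, they take a Kan--Thurston group together with its map to $\IC P^\infty$. They enlarge the group by a free product and an HNN extension over which the map extends, and then pull back the universal circle bundle.

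We also enlarge a group by graphs of groups while carrying along a map to a fixed space. We use the enlargements to fill cycles with uniform control of the norm, and we repeat them infinitely often. The map therefore has to stay bounded \emph{with the same bound} at every step. The gluing theorem which achieves this is Theorem~\ref{thm:glue}.

Pulling back the circle bundle at the end gives our second result.

\begin{thmB*}
For every $1\le k\le\infty$ there is a countable group $G$ with a central subgroup $\IQ$ such that
\[H_b^\ast(G)\cong H^\ast(\IC P^k;\IR)\quad\text{and}\quad H^\ast(G;\IR)\cong H^\ast(S^{2k+1};\IR).\]
Its comparison map vanishes in all positive degrees.
\end{thmB*}

We do not obtain finitely generated groups, and we do not treat arbitrary simply connected spaces; see Remark~\ref{rem:limits}.

\section{Alternating cochains and rational homotopy types}

We first describe maps into the rational homotopy type of $A$ by cochains, so that it makes sense to ask for such a map to be bounded.

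\begin{nota}
Let $X$ be a set. An element of $X^{k+1}$ is a tuple of dimension $k$, and its sub-tuples are its faces. A $p$-\emph{cochain} on $X$ is an alternating function $X^{p+1}\to\IQ$. We write $\delta$ for the usual coboundary and $\|\cdot\|$ for the supremum norm. Chains have real coefficients and are not normalized, and $|\cdot|$ is their $\ell^1$-norm. Finally, $\Prob(X)$ is the set of finitely supported rational probability measures on $X$.
\qed
\end{nota}

For a $p$-cochain $a$ and a tuple $\tau=(x_0,\ldots,x_k)$ we have the Whitney form
\[W_\tau(a)=p!\sum_{i_0<\dots<i_p}a(x_{i_0},\ldots,x_{i_p})\sum_{l=0}^p(-1)^l\,t_{i_l}\,dt_{i_0}\wedge\dots\wedge\widehat{dt_{i_l}}\wedge\dots\wedge dt_{i_p}\]
on the standard simplex $\Delta^k$. It is natural in $\tau$, satisfies $dW_\tau(a)=W_\tau(\delta a)$, and its integrals over the $p$-faces are the values of $a$; see \cite{Whitney,Dupont}. For cochains $a_1,a_2$ of degrees $p,q$ and $\tau$ of dimension $p+q$ we put
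\[(a_1\cdot a_2)(\tau):=\int_{\Delta^{p+q}}W_\tau(a_1)\wedge W_\tau(a_2).\]
We write $\hat a$ for the multi-affine extension of $a$ to $\Prob(X)$.

\begin{lem}\label{lem:product}
\begin{enumerate}
\item The product is natural in $X$ and satisfies the Leibniz rule. The number $(a_1\cdot a_2)(\tau)$ is a universal rational bilinear expression in the values of $a_1$ and $a_2$ on faces of $\tau$.
\item For cocycles we have $W_\tau(a_1\cdot a_2)=W_\tau(a_1)\wedge W_\tau(a_2)$. Hence the cocycles form a graded-commutative algebra.
\item The map $a\mapsto\hat a$ preserves the norm, commutes with $\delta$, and is multiplicative on cocycles. Moreover, $|\hat a(\mu_0,\mu_1,\ldots)|\le\|\mu_0-\mu_1\|_1\,\|a\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim 1 follows from the definition and Stokes' theorem. The Whitney forms of cocycles are exactly the rational forms with constant coefficients. These are closed under wedge products, which gives Claim 2.

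For Claim 3 we may assume that $X$ is finite. If $a$ is a cocycle, then $\hat a(\mu_0,\ldots,\mu_p)$ is the integral of the constant form $W(a)$ over the affine simplex with vertices $\mu_i$: both expressions are multi-affine, and they agree on Dirac measures. So Whitney forms of $\hat a$ are affine pull-backs of $W(a)$, and multiplicativity follows from Claim 2. The inequality follows from $\hat a(\mu_1,\mu_1,\ldots)=0$. The other assertions are immediate.
\end{proof}

Fix $A$ as in \eqref{eq:A} for the rest of the paper. After rescaling the $w_j$ we may assume that $P_j(c)$ is integer-valued whenever the $c_i$ are integer-valued cocycles of degrees $|u_i|$.

\begin{defn}
A \emph{structure} on $X$ is a family $\Phi=(c_i,b_j)$ of cochains of degrees $|u_i|$ and $|w_j|$ with
\[\delta c_i=0,\qquad \delta b_j=P_j(c).\]
The structures on the sets $[k]=\{0,\ldots,k\}$ form a countable simplicial set $\calS$, whose simplices we call \emph{types}. Let $\calS(r)\subset\calS$ consist of the types all of whose values lie in $[-r,r]$.
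\qed
\end{defn}

Given a structure on $X$, every tuple of $X$ has a type. By Lemma~\ref{lem:product} every structure extends to $\Prob(X)$ with the same norms.

\begin{thm}[Sullivan \cite{Sullivan}; see also \cite{FHT,GM}]\label{thm:sullivan}
The assignment $u_i\mapsto W(c_i)$, $w_j\mapsto W(b_j)$ is a quasi-isomorphism from $A$ to the polynomial de Rham algebra of $\calS$. In particular, $H^\ast(\calS;\IR)\cong H^\ast(A)\otimes\IR$.
\end{thm}

\begin{proof}
The assignment commutes with $d$ by Lemma~\ref{lem:product}. The $c_i$ alone form the standard simplicial model of $\prod_iK(\IQ,|u_i|)$, whose rational cohomology is free on the fundamental classes. Adding $b_j$ gives a principal $K(\IQ,|w_j|)$-fibration, and $W(b_j)$ restricts to the fundamental class of the fibre.

Now apply the Hirsch lemma once for each $j$. It says that for such a fibration over a simply connected base of finite rational type, a model of the total space is obtained from a model of the base by adjoining a form which restricts to the fundamental class of the fibre and whose differential comes from the model of the base.
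\end{proof}

The next lemma is a variant of Gromov's averaging over amenable fibres \cite{Gromov}.

\begin{lem}\label{lem:types}
For all $m\ge1$ and $r>0$ there are $r_0\in(0,r]$ and $\kappa>0$ with the following properties.
\begin{enumerate}
\item The map $H_m(\calS(r);\IR)\to H_m(\calS;\IR)$ is onto.
\item If an $m$-cycle $z$ of $\calS(r_0)$ bounds in $\calS$, then it bounds a chain of $\calS(r)$ of norm at most $\kappa|z|$.
\end{enumerate}
\end{lem}

\begin{proof}
For rational $\lambda>0$ the scaling $c_i\mapsto\lambda^{|u_i|}c_i$, $b_j\mapsto\lambda^{|w_j|+1}b_j$ is an automorphism of $\calS$. So it suffices to prove the lemma for $r_0=1$ and some large $r$. Claim 1 then holds because $H_m(\calS;\IR)$ is finite-dimensional.

For Claim 2 we round types to integer types. Let $\Theta=(\theta_i,\theta_j')$ be cochains of degrees $|u_i|-1$ and $|w_j|-1$. Replacing the factors of each monomial one at a time and using the Leibniz rule, we obtain cochains $T_j(c,\theta)$ with
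\[\delta T_j(c,\theta)=P_j(c+\delta\theta)-P_j(c).\]
They are given by universal rational polynomials in the values on faces, and they vanish for $\theta=0$. Hence
\[\Theta\cdot\Phi:=(c_i+\delta\theta_i,\ b_j+T_j(c,\theta)+\delta\theta_j')\]
is again a structure.

Let $z$ be an $m$-cycle of $\calS(1)$. Choose $N$ such that all types occurring in $z$ have values in $\frac1N\IZ$. Choose $N'$ such that $b_j+T_j(c,\theta)$ has values in $\frac1{N'}\IZ$ whenever $c,b,\theta$ have values in $\frac1N\IZ$. For a type $\Phi\in\calS(1)_k$ with values in $\frac1N\IZ$, let $D(\Phi)$ be the finite set of all $\Theta$ on $[k]$ such that
\begin{itemize}
\item on increasing tuples, $\theta_i$ has values in $[0,1)\cap\frac1N\IZ$ and $\theta_j'$ has values in $[0,1)\cap\frac1{N'}\IZ$, and
\item $\Theta\cdot\Phi$ is integer-valued.
\end{itemize}
Thus we first solve $\delta\theta_i\equiv-c_i$ and then $\delta\theta_j'\equiv-b_j-T_j(c,\theta)$ modulo $\IZ$. The second right-hand side is a cocycle modulo $\IZ$, since $P_j(c+\delta\theta)$ is integer-valued.

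A simplex is acyclic relative to a face. So at both steps every solution on a face extends, and the number of extensions is the order of a fixed group of relative cocycles. Therefore $D(\Phi)$ is non-empty, and every restriction $D(\Phi)\to D(d_l\Phi)$ is onto with fibres of equal size.

For $\Theta\in D(\Phi)$, pull $\Phi$ back to $[k]\times\{0,1\}$. Act on it by the cochains which equal $\Theta$ on tuples in $[k]\times\{1\}$ and vanish on all other tuples. The resulting structure restricts to $\Phi$ and to $\Theta\cdot\Phi$ on the two levels, and its values are bounded by a number $r_1$ depending only on $A$. Apply the prism operator and average over $D(\Phi)$. Since the fibres above have equal size, this is a chain homotopy. It gives
\[z'-z=\partial y\ \text{ in }\calS(r_1),\qquad |y|\le(m+1)|z|,\qquad |z'|\le|z|,\]
where $z'$ involves only integer-valued types.

So $z'$ lies in a finite-dimensional space of chains which does not depend on $z$. Choose a basis of the subspace of those chains which bound in $\calS$, and a filling for each basis element. These fillings lie in some $\calS(r)$ with $r\ge r_1$, and they provide the required linear bound.
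\end{proof}

\section{Discussion of the problem}

\subsection{Bounded-cohomological dimension}

Since $H_b^1(\Gamma)=0$ for all groups, the value $\bcd=1$ does not occur.

\begin{rem}\label{rem:known}
The following results are the closest ones known to us.
\begin{enumerate}
\item We have $\bcd=0$ for amenable groups \cite{Gromov}, for the group of compactly supported homeomorphisms of $\IR^n$ (Matsumoto--Morita \cite{MM}), for mitotic groups (L\"oh \cite{Loeh}), for binate groups (Fournier-Facio--L\"oh--Moraschini \cite{FLM2}) and for Thompson's group $F$ (Monod \cite{MonodF}).
\item Groups with $\bcd=\infty$ were constructed in \cite{Loeh}, and finitely presented ones in \cite{FLM1}.
\item Monod and Nariman \cite{MN} showed that the bounded cohomology of the group of orientation-preserving homeomorphisms of the circle is the polynomial algebra on the Euler class. So this group realizes $\IC P^\infty$ in bounded cohomology. From their work we borrow the idea of computing with a complex of orbits whose stabilizers are boundedly acyclic.
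\item Monod \cite{MonodICM} asked whether continuous bounded cohomology and continuous cohomology agree for semisimple Lie groups with finite center. By \cite{MonodFlat}, a positive answer in all degrees would give examples of finite non-zero $\bcd$ such as $\mathrm{SL}_2(\IQ)$. This route could only lead to the cohomology of compact symmetric spaces. Our construction is independent of it.\qed
\end{enumerate}
\end{rem}

\subsection{Uniform boundary condition}

We write $C_\ast(\Gamma)=\IR[\Gamma^{\ast+1}]_\Gamma$ for the chain complex of a group.

\begin{thm}[{\cite[Theorem 2.8]{MM}}]\label{thm:MM}
The comparison map $H_b^{q+1}(\Gamma)\to H^{q+1}(\Gamma;\IR)$ is injective if and only if there is a constant $\kappa$ such that every boundary $z\in C_q(\Gamma)$ bounds a chain of norm at most $\kappa|z|$.
\end{thm}

A group $B$ is \emph{mitotic} if for every finitely generated subgroup $B_0$ there are $s,d\in B$ with $[g,h^s]=1$ and $g^d=gg^s$ for all $g,h\in B_0$.

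\begin{thm}[\cite{BDH,Loeh}]\label{thm:mitotic}
Every countable group embeds into a countable mitotic group. The homology and the bounded cohomology of a mitotic group vanish in all positive degrees.
\end{thm}

\begin{lem}\label{lem:uniform}
For every $q\ge1$ there is $\lambda_q$ with the following property. If $B$ is a countable mitotic subgroup of a group $G$, then every $q$-cycle $z$ of $\IR[G^{\ast+1}]_B$ bounds a chain of norm at most $\lambda_q|z|$.
\end{lem}

\begin{proof}
First let $G=B$. A constant exists for each $B$ by Theorems~\ref{thm:MM} and~\ref{thm:mitotic}. A countable direct sum of countable mitotic groups is mitotic and retracts onto each summand. So the optimal constants cannot be unbounded.

In general, choose a $B$-equivariant retraction of sets $G\to B$. It induces a chain map of norm one, and the prism operator is a homotopy of norm at most $q+1$ between this map and the identity.
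\end{proof}

\section{Trees of complexes}

In this section we extend structures over tree-like unions without increasing their norm. For amenable edge groups, cocycles were extended along Bass--Serre trees by means of medians in \cite{BBFIPP}. Explicit primitives for cup products on trees go back to Heuer \cite{Heuer} and, independently, to Bucher and Monod. Our situation differs in that the pieces meet in simplices on which the cochains need not vanish.

\begin{defn}
A \emph{complex} is a simplicial complex with a linear order on each simplex, compatible with faces. Actions and identifications always preserve these orders. Cochains and structures on a complex are defined on \emph{all} tuples of its vertices.

Two vertices are \emph{close} if their distance in the $1$-skeleton is at most $2$. A tuple is \emph{crowded} if two of its entries are close. A cochain is \emph{$\varepsilon$-thin} if its values on crowded tuples lie in $[-\varepsilon,\varepsilon]$. It is \emph{$\varepsilon$-continuous} if replacing one entry by a close vertex changes its value by at most $\varepsilon$.
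\qed
\end{defn}

\begin{lem}\label{lem:thin}
An $\varepsilon$-continuous cochain is $\varepsilon$-thin. If a $p$-cochain $a$ and $\delta a$ are both $\varepsilon$-thin, then $a$ is $(p+1)\varepsilon$-continuous. A product of two bounded $\varepsilon$-continuous cochains is $C\varepsilon$-continuous, where $C$ depends only on their degrees and norms.
\end{lem}

\begin{proof}
For the first claim, replace one member of a close pair by the other. For the second, expand $\delta a(x,x',\ldots)$ with $x,x'$ close. The third follows from Lemma~\ref{lem:product}.
\end{proof}

\subsection{Retractions}

A \emph{tree of complexes} consists of a tree $T$, a complex $Z_v$ for each vertex $v$, and for each edge $e=\{v,v'\}$ an identification of a non-empty simplex of $Z_v$ with a simplex of $Z_{v'}$. We call the $Z_v$ \emph{sheets} and the identified simplices \emph{gates}. We assume that all gates have at most $L$ vertices.

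Let $Z$ be the glued complex and $X$ its vertex set. A \emph{node} $\nu$ is a vertex or an edge of $T$, and $X_\nu\subset X$ is the vertex set of the corresponding sheet or gate. For $x\in X$, the nodes $\nu$ with $x\in X_\nu$ form a subtree $T_x$.

\begin{defn}
Define $\rho_\nu\colon X\to X_\nu$ as follows. If $x\in X_\nu$, put $\rho_\nu x=x$. Otherwise let $e$ be the last edge on the path from $T_x$ to $\nu$, where $e=\nu$ if $\nu$ is an edge. Among the points $y\in X_e$ which minimize $\dist(T_x,T_y)$, let $\rho_\nu x$ be the first in the order of the gate.
\qed
\end{defn}

The following property is immediate from the definition:
\begin{equation}\label{eq:R}
\parbox{0.85\textwidth}{If $e$ is an edge at $v$ and $T_x$ meets the side of $e$ opposite to $v$, then $\rho_vx=\rho_ex\in X_e$.}
\end{equation}
In particular, $\rho_\nu$ maps every sheet other than $Z_\nu$ into a single gate. So it sends adjacent vertices to adjacent or equal ones, and close vertices to close ones. Hence two vertices of a sheet are close in the sheet if and only if they are close in $Z$.

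Let $\tau=(x_0,\ldots,x_k)$ be a tuple and $F$ a function of two tuples of dimension $k$. Choose a finite subtree $S\subset T$ meeting all $T_{x_i}$, and put
\[\ssum F(\tau,\rho_\nu\tau):=\sum_{v\in S}F(\tau,\rho_v\tau)-\sum_{e\in S}F(\tau,\rho_e\tau).\]
This does not depend on $S$: if we attach a new edge and a new vertex to $S$, then their terms cancel by \eqref{eq:R}. We call $F$ \emph{reduced} if $F(\tau,\sigma)=0$ whenever $\sigma$ has at most two distinct entries.

\begin{lem}\label{lem:count}
There is $N=N(k,L)$ such that, for every $\tau$ of dimension $k$ and every reduced $F$, the signed sum equals the sum of at most $N$ of its terms.
\end{lem}

\begin{proof}
Choose a vertex in each $T_{x_i}$, let $S$ be the convex hull of these vertices, and take one of them as the root. Pair every other vertex $v\in S$ with the edge $e$ at $v$ pointing to the root. Call $v$ \emph{active} if $\rho_v\tau\ne\rho_e\tau$ and one of these tuples has at least three distinct entries. Inactive pairs contribute zero, so it suffices to bound the number of active vertices.

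Mark the chosen vertices, the branch points of $S$, and for each $i$ the vertices of $T_{x_i}\cap S$ which are incident to an edge of $S$ outside $T_{x_i}$. As $S$ has at most $k+1$ leaves, the number of marked vertices is bounded in terms of $k$. So is the number of segments into which they cut $S$.

Consider one segment. Let $e_0,\ldots,e_\ell$ be its edges, numbered away from the root, and let $v_j$ be the vertex between $e_{j-1}$ and $e_j$. Write $Y_j=X_{e_j}$. Each entry $x$ of $\tau$ either lies in all $Y_j$, or $T_x$ lies before $e_0$, or $T_x$ lies after $e_\ell$. In the last two cases we call $x$ \emph{near} and \emph{far}, respectively. By \eqref{eq:R}, the tuples $\rho_{v_j}\tau$ and $\rho_{e_{j-1}}\tau$ differ only if $\rho_{e_j}x\neq\rho_{e_{j-1}}x$ for a far entry $x$.

Let $x$ be far, and let $j\le a$ be indices with $Y_j\cap Y_a\neq\emptyset$. For $y\in Y_j\cap Y_a$ the tree $T_y$ is strictly nearer to $T_x$ than for $y\in Y_j\setminus Y_a$. Hence $\rho_{e_j}x$ is the best point of $Y_j\cap Y_a$ with respect to a fixed linear order on $Y_a$. These sets shrink as $j$ decreases. So $\rho_{e_j}x$ changes fewer than $L$ times in this range of $j$.

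Now let $a$ be maximal with $Y_0\cap Y_a\neq\emptyset$, and let $b$ be minimal with $Y_b\cap Y_\ell\neq\emptyset$. Applying the last paragraph to $a$ and to $\ell$, we find at most $2(k+1)L$ active vertices $v_j$ with $j\le a$ or $j>b$.

If $a+1<j<b$, then $Y_{j-1}$ and $Y_j$ are disjoint from $Y_0$ and $Y_\ell$. So all entries are near or far. For two far entries $x,x'$, the difference $\dist(T_x,T_y)-\dist(T_{x'},T_y)$ is independent of $y\in Y_{j-1}\cup Y_j$. Thus all far entries have the same image at $v_j$, and likewise at $e_{j-1}$. The same holds for the near entries, and so $v_j$ is inactive. Only $j=a+1$ and $j=b$ remain.
\end{proof}

A tuple $\tau$ of dimension at least $2$ is \emph{generic at $v$} if $\rho_v\tau$ is not crowded. It is \emph{generic} if this holds for some vertex $v$. Its faces of dimension at least $2$ are then generic at $v$ as well. Crowded tuples are never generic. If $\tau$ is not generic, then $\rho_\nu\tau$ is crowded for every node $\nu$.

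\begin{lem}\label{lem:generic}
Let $\tau$ be generic at $v$.
\begin{enumerate}
\item Each component of $T\setminus\{v\}$ meets at most one $T_{x_i}$, and $\rho_\nu\tau$ is crowded for all $\nu\ne v$.
\item Let $\nu\ne v$ be a node on the path from $v$ to $T_{x_i}$. Then for all $j\ne i$ we have $\rho_\nu x_j=\rho_\nu\rho_vx_j=o_\nu$, where the point $o_\nu$ depends only on $v$ and $\nu$.
\item If $F$ is reduced, then the signed sum equals $F(\tau,\rho_v\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
If a component met two of the trees, then two entries of $\rho_v\tau$ would lie in one gate by \eqref{eq:R}. So at any other vertex all but at most one of the entries are retracted into the gate pointing to $v$. This proves Claim 1.

For Claim 2, let $e$ be the first edge of the path, so that $\rho_vx_i\in X_e$. Let $y$ lie in the last gate on the way from $v$ to $\nu$. If $x_j\in X_v$, then $x_j\notin X_e$, and so $\dist(T_{x_j},T_y)=\dist(v,T_y)$.

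If $x_j\notin X_v$, let $e'$ be the edge at $v$ pointing to $T_{x_j}$. Then $X_e\cap X_{e'}=\emptyset$, since $\rho_vx_i$ and $\rho_vx_j$ are not close. So $T_y$ does not contain $e'$, and
\[\dist(T_{x_j},T_y)=\dist(T_{x_j},v)+\dist(v,T_y).\]
In both cases $\rho_\nu x_j$ is the first point $y$ minimizing $\dist(v,T_y)$, which we call $o_\nu$. The same argument applies to $\rho_vx_j$ in place of $x_j$.

For Claim 3, take for $S$ the union of the paths from $v$ to the $T_{x_i}$. By Claim 2, at each node $\nu\neq v$ of $S$ the tuple $\rho_\nu\tau$ has at most two distinct entries.
\end{proof}

\subsection{Cochains and their products}

A \emph{sheetwise} cochain is a family of cochains on the sheets which agree on the gates. For a sheetwise cochain $a$ of degree at least $2$ we define a cochain on $X$ by
\[a'(\tau):=\ssum a(\rho_\nu\tau).\]
It restricts to $a$ on every sheet, and $\delta(a')=(\delta a)'$. If $a$ is $\varepsilon$-thin on all sheets, then Lemmas~\ref{lem:count} and~\ref{lem:generic} give
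\begin{equation}\label{eq:dichotomy}
a'(\tau)=a(\rho_v\tau)\ \text{ if $\tau$ is generic at $v$},\qquad |a'(\tau)|\le N\varepsilon\ \text{ if $\tau$ is not generic}.
\end{equation}

The map $a\mapsto a'$ is not multiplicative, and the next proposition corrects this. Below we assume $\varepsilon\le1$. The constants in $O(\varepsilon)$ may depend on $A$ and $L$, whereas $C_A$ denotes constants depending only on $A$.

\begin{prop}\label{prop:cross}
Let $c_i$ be sheetwise $\varepsilon$-thin cocycles of degrees $|u_i|$ and norm at most $1$. For every $j$ there is a cochain $\eta_j$ on $X$ such that
\begin{enumerate}
\item $\delta\eta_j=P_j(c')-P_j(c)'$,
\item $\eta_j$ vanishes on generic tuples and on tuples contained in a sheet,
\item $\eta_j$ is $O(\varepsilon)$-thin and $\|\eta_j\|\le C_A+O(\varepsilon)$.
\end{enumerate}
The construction is invariant under all symmetries of the given data.
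\end{prop}

\begin{proof}
By linearity it suffices to construct such a cochain $\eta_P$ for a monomial $P$. We use induction on its length. For a generator we take $\eta_P=0$.

Let $P=u_iQ$, and put $\alpha=c_i$ and $\beta=Q(c)$. These are sheetwise cocycles of degrees $p,q\ge2$. By Lemma~\ref{lem:thin} they are $O(\varepsilon)$-continuous on every sheet, and their norms are at most $C_A$. By \eqref{eq:dichotomy} the cocycles $\alpha'$ and $\beta'$ have norm at most $C_A+O(\varepsilon)$ and are $O(\varepsilon)$-thin, hence $O(\varepsilon)$-continuous.

\paragraph{A primitive.} Let $h_\nu$ be the antisymmetrization of the prism cochain
\[(x_0,\ldots,x_{p-1})\mapsto\sum_{l=0}^{p-1}(-1)^l\,\alpha'(\rho_\nu x_0,\ldots,\rho_\nu x_l,x_l,\ldots,x_{p-1}).\]
Then $\delta h_\nu=\alpha'-\rho_\nu^\ast\alpha$ and $\|h_\nu\|\le p\|\alpha'\|$, and $h_\nu$ is $O(\varepsilon)$-continuous. The number $(h_\nu\cdot\rho_\nu^\ast\beta)(\tau)$ is a function of $\tau$ and $\rho_\nu\tau$ alone, and this function is reduced since $q\ge2$. So we may define
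\[H(\tau):=\ssum(h_\nu\cdot\rho_\nu^\ast\beta)(\tau).\]
The Leibniz rule gives
\[\delta H=\ssum(\alpha'-\rho_\nu^\ast\alpha)\cdot\rho_\nu^\ast\beta=\alpha'\cdot\beta'-(\alpha\cdot\beta)'.\]
If $\tau$ lies in $Z_v$, we may take $S=\{v\}$. Then all tuples in the prism have a repeated entry, so $H(\tau)=0$.

\paragraph{Estimates.} By Lemma~\ref{lem:count} we only have to consider $N$ summands of $H(\tau)$. Each summand is $O(\varepsilon)$-thin by Lemma~\ref{lem:thin}, and hence so is $H$.

Expand the summands into products of values on faces of $\tau$. For a fixed $q$-dimensional face $\sigma$, Lemma~\ref{lem:generic} shows that $\rho_\nu\sigma$ is crowded for all but at most one node $\nu$. So $\beta(\rho_\nu\sigma)=O(\varepsilon)$ with at most one exception. This gives $\|H\|\le C_A+O(\varepsilon)$.

\paragraph{Generic tuples.} Let $\tau$ be generic at $v$, so that $H(\tau)=(h_v\cdot\rho_v^\ast\beta)(\tau)$. Let $(x_0,\ldots,x_{p-1})$ be a face of $\tau$, in any order, and consider
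\[\pi=(\rho_vx_0,\ldots,\rho_vx_l,x_l,\ldots,x_{p-1}).\]
We compute $\alpha'(\pi)$ on the union of the paths from $v$ to the $T_{x_i}$, using Lemma~\ref{lem:generic}. The tuple $\rho_v\pi$ has a repeated entry. On the path to $T_{x_i}$ with $i\neq l$, the tuples $\rho_\nu\pi$ have at most two distinct entries. On the path to $T_{x_l}$ they consist of $\rho_\nu\rho_vx_l$, $\rho_\nu x_l$ and $p-1$ copies of $o_\nu$.

If $p\ge3$, it follows that $\alpha'(\pi)=0$, and so $H(\tau)=0$. In this case we put $\zeta=0$.

If $p=2$, we get $h_v(x_0,x_1)=f_v(x_0)-f_v(x_1)$. Here $f_v(x)$ is the signed sum of the numbers $\alpha(\rho_\nu\rho_vx,\rho_\nu x,o_\nu)$ over the nodes $\nu\neq v$ on the path from $v$ to $T_x$. In particular, $f_v=0$ on $X_v$.

We have $f_v(x_0)=\alpha'(\rho_vx_0,x_0,x_1)$, and this triple is not generic. Indeed, at $v$ it has a repeated entry, and at any other vertex two of its entries are retracted into the gate pointing to $v$. So $f_v=O(\varepsilon)$ on the entries of any tuple which is generic at $v$. Define a $q$-cochain by
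\[\zeta(\sigma):=\begin{cases}(f_v\cdot\rho_v^\ast\beta)(\sigma)&\text{if $\sigma$ is generic at $v$,}\\0&\text{if $\sigma$ is not generic.}\end{cases}\]
Then $\|\zeta\|=O(\varepsilon)$, and $\zeta$ vanishes on the sheets. Since $h_v=-\delta f_v$ on the faces of $\tau$, we have $(H+\delta\zeta)(\tau)=0$.

\paragraph{The induction step.} Put
\[\eta_P:=H+\delta\zeta+(-1)^p\alpha'\cdot\eta_Q.\]
Its coboundary is $\alpha'\cdot\beta'-(\alpha\cdot\beta)'+\alpha'\cdot(Q(c')-\beta')=P(c')-P(c)'$. Claim 2 and the norm bound follow from the above and the induction hypothesis. Finally, $\eta_Q$ and $\delta\eta_Q$ are $O(\varepsilon)$-thin, so $\alpha'\cdot\eta_Q$ is $O(\varepsilon)$-thin by Lemma~\ref{lem:thin}.

No choices depending on the tree of complexes were made, which gives the invariance.
\end{proof}

\subsection{The gluing theorem}

Fix $M:=C_A+1$, where $C_A$ is the constant in Claim 3 of Proposition~\ref{prop:cross}. It is essential that $M$ does not depend on $L$. We call a structure \emph{admissible} if $\|c_i\|\le1$ and $\|b_j\|\le M$ for all $i,j$, and \emph{$\varepsilon$-thin} if all its cochains are $\varepsilon$-thin.

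\begin{thm}\label{thm:glue}
For every $L$ there are $\varepsilon_0>0$ and $C\ge1$ with the following property. Let $\varepsilon\le\varepsilon_0$, and suppose that the sheets of a tree of complexes carry admissible $\varepsilon$-thin structures which agree on the gates.

Then these extend to an admissible $C\varepsilon$-thin structure on the glued complex, which is invariant under all symmetries of the data.
\end{thm}

\begin{proof}
Take the cochains $c_i'$ and $b_j'+\eta_j$. By Proposition~\ref{prop:cross} they form an invariant structure extending the given ones. Together with \eqref{eq:dichotomy}, the proposition also shows that this structure is $O(\varepsilon)$-thin.

On a tuple $\tau$ which is generic at $v$, the values are exactly $c_i(\rho_v\tau)$ and $b_j(\rho_v\tau)$. On all other tuples they are bounded by $O(\varepsilon)$ and $C_A+O(\varepsilon)$, respectively. So the structure is admissible if $\varepsilon$ is small enough.
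\end{proof}

We will apply this to graphs of groups \cite{Serre}. Suppose that each vertex group acts on a complex with an invariant structure. Suppose further that each edge group fixes a simplex in both adjacent complexes, and that these two simplices have the same type. Then the fundamental group acts on a tree of complexes over the Bass--Serre tree, and it preserves the structure given by Theorem~\ref{thm:glue}.

\section{Construction of the groups}

A \emph{structured group} is a countable group $\Gamma$ with an admissible structure on the set $\Gamma$ which is invariant under left translations. Sending a tuple to its type defines a chain map
\[t\colon C_\ast(\Gamma)\to C_\ast(\calS).\]
We first improve this map in a single degree, and then iterate.

\subsection{One enlargement}

\begin{prop}\label{prop:step}
For every $m\ge1$ there is a constant $\kappa_m$ with the following property. Every structured group $\Gamma$ is contained in a structured group $\Gamma'$, whose structure extends that of $\Gamma$, such that
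\begin{enumerate}
\item $t_\ast\colon H_m(\Gamma';\IR)\to H_m(\calS;\IR)$ is onto, and
\item if $z\in C_m(\Gamma)$ is a cycle and $t(z)$ bounds in $\calS$, then $z$ bounds a chain in $C_{m+1}(\Gamma')$ of norm at most $\kappa_m|z|$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L=m+2$. Choose $r\in(0,1]$ so small that Theorem~\ref{thm:glue} can be applied $m+3$ times in succession, starting from $r$-thin structures. Let $r_0$ and $\kappa$ be given by Lemma~\ref{lem:types}. All constants in this proof depend only on $A$ and $m$.

\paragraph{Subdivision.} Consider the semi-simplicial set with $n$-simplices $\Gamma^{n+1}$ for $n\le m+1$. Let $Z$ be an iterated barycentric subdivision of it, with at least two iterations and with its usual orders. Then $Z$ is a complex on which $\Gamma$ acts freely.

Barycentric coordinates map the vertices of $Z$ equivariantly to $\Prob(\Gamma)$. We subdivide until adjacent vertices have images at $\ell^1$-distance at most $r_0/(2M)$. The number of iterations needed does not depend on $\Gamma$.

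Pull back the multi-affine extension of the structure of $\Gamma$. By Lemma~\ref{lem:product} we get an invariant, admissible and $r_0$-thin structure on $Z$. On the original vertices it is the given structure. All simplices of $Z$ have types in $\calS(r_0)$.

\paragraph{Identifying simplices of equal type.} We form a graph of groups with trivial edge groups. One vertex carries $\Gamma$ acting on $Z$. For each type $\sigma\in\calS(r)$ of dimension at most $m+1$ there is a further vertex, which carries the trivial group acting on a simplex $\Delta_\sigma$ with structure $\sigma$. The edges are the following:
\begin{itemize}
\item for each $\Gamma$-orbit of simplices of $Z$, an edge identifying a representative with $\Delta_\sigma$, where $\sigma$ is its type;
\item for each $\sigma$ of positive dimension and each $l$, an edge identifying the $l$-th face of $\Delta_\sigma$ with $\Delta_{d_l\sigma}$.
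\end{itemize}
This graph is countable. It is connected because there is only one type of dimension zero.

Its fundamental group is a free product of $\Gamma$ with a free group. It acts on the glued complex and preserves the structure provided by Theorem~\ref{thm:glue}. Two simplices now lie in the same orbit if and only if they have the same type, and the types which occur are exactly those of $\calS(r)$ of dimension at most $m+1$.

\paragraph{Enlarging the stabilizers.} For $n=m+1,m,\ldots,0$, in this order, we do the following. Choose a simplex $Y$ in each orbit of $n$-simplices of the current complex, and embed its stabilizer into a countable mitotic group $B_Y$. Amalgamate the current group with all the $B_Y$ along these stabilizers. Let $B_Y$ act trivially on a copy of $Y$, and apply Theorem~\ref{thm:glue}.

This does not change the set of orbits of simplices. A simplex of dimension greater than $n$ lies in only one sheet, so its stabilizer does not change either. The sheets containing $Y$ form the star of the vertex of the Bass--Serre tree with group $B_Y$. Hence the new stabilizer of $Y$ is $B_Y$.

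In the end we have a countable group $\Gamma'\supset\Gamma$ acting on a complex $Z'\supset Z$, with vertex set $X'$ and an invariant admissible structure. All stabilizers of simplices are mitotic, and $Z'/\Gamma'$ is the semi-simplicial set of the types in $\calS(r)$ of dimension at most $m+1$. We pull the structure back to $\Gamma'$ along the orbit map of the vertex $1\in\Gamma\subset Z$. This extends the structure of $\Gamma$.

\paragraph{A double complex.} Consider
\[D_{p,q}:=\big(C_p(Z')\otimes\IR[\Gamma'^{\,q+1}]\big)_{\Gamma'}\]
with its $\ell^1$-norm. The two augmentations give chain maps of norm at most one,
\[\varphi\colon\Tot D\to C_\ast(\calS(r)),\qquad \psi\colon\Tot D\to C_\ast(\Gamma').\]
In degrees up to $m+1$ the map $\varphi$ has a linear section $s$ of norm one.

As maps into $C_\ast(\calS)$, the maps $\varphi$ and $t\psi$ are chain homotopic. Indeed, both are obtained by taking types after applying an equivariant, augmentation-preserving chain map from the free complex $C_\ast(Z')\otimes\IR[\Gamma'^{\,\ast+1}]$ to the resolution $\IR[X'^{\,\ast+1}]$ of $\IR$. Any two such chain maps are equivariantly homotopic.

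The $p$-th column of $D$ is the $\ell^1$-direct sum of the complexes $\IR[\Gamma'^{\,\ast+1}]_{B_Y}$, where $Y$ runs over representatives of the orbits of $p$-simplices. So the columns of $\ker\varphi$ are exact, with uniformly bounded fillings in each degree. For $q\geq1$ this is Lemma~\ref{lem:uniform}, and for $q=0$ we join every point to a base point.

In a cycle of $\Tot(\ker\varphi)$, the component with the largest $p$ is a vertical cycle. Subtracting the total boundary of a vertical filling lowers the largest $p$. After at most $m+1$ such steps we obtain, for a constant $\lambda$:
\begin{equation}\label{eq:fill}
\parbox{0.85\textwidth}{Every cycle $x$ of degree at most $m$ in $\ker\varphi$ bounds a chain in $\ker\varphi$ of norm at most $\lambda|x|$.}
\end{equation}

\paragraph{Proof of Claim 1.} By Lemma~\ref{lem:types}, every class in $H_m(\calS;\IR)$ is represented by a cycle $y$ of $\calS(r)$. Applying \eqref{eq:fill} to $\partial s(y)$, we can correct $s(y)$ to a cycle $x$ with $\varphi(x)=y$. Then $t\psi(x)$ is homologous to $y$.

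\paragraph{Proof of Claim 2.} Let $\sd$ be the subdivision chain map into $C_\ast(Z)$. The Alexander--Whitney formula
\[\Psi(g_0,\ldots,g_n):=\sum_{l=0}^n\sd(g_0,\ldots,g_l)\otimes(g_l,\ldots,g_n)\]
defines a chain map $C_\ast(\Gamma)\to\Tot D$ in degrees up to $m+1$. Its norm is bounded independently of $\Gamma$. The composition $\psi\Psi$ is the inclusion $C_\ast(\Gamma)\to C_\ast(\Gamma')$, and $\varphi\Psi$ has values in $C_\ast(\calS(r_0))$.

Let $z$ be as in Claim 2. Then $\varphi\Psi(z)$ is homologous to $t(z)$, so it bounds in $\calS$. By Lemma~\ref{lem:types} we have $\varphi\Psi(z)=\partial y$ in $\calS(r)$ with $|y|\le\kappa|\Psi(z)|$. Now $\Psi(z)-\partial s(y)$ is a cycle in $\ker\varphi$. By \eqref{eq:fill}, the cycle $\Psi(z)$ therefore bounds a chain of norm at most $\kappa_m|z|$, for a suitable constant $\kappa_m$. Applying $\psi$ finishes the proof.
\end{proof}

\subsection{Spheres and homogeneous spaces}

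\begin{proof}[Proof of Theorem A]
Let $\Gamma_0$ be the given countable group, equipped with the zero structure. Choose a sequence $(m_n)_{n\geq 0}$ in which every positive integer occurs infinitely often. Let $\Gamma_{n+1}$ be obtained from $\Gamma_n$ by Proposition~\ref{prop:step} with $m=m_n$. The union $\Gamma=\bigcup_n\Gamma_n$ is a structured group.

Fix $m\ge1$. By Claim 1 of the proposition, $t_\ast\colon H_m(\Gamma;\IR)\to H_m(\calS;\IR)$ is onto. Every $m$-cycle $z$ of $\Gamma$ comes from some $\Gamma_n$ with $m_n=m$. If $t(z)$ bounds, then by Claim 2 the cycle $z$ bounds a chain of norm at most $\kappa_m|z|$. This has two consequences.

First, $t_\ast$ is an isomorphism. Since $t$ is induced by a simplicial map $B\Gamma\to\calS$, Theorem~\ref{thm:sullivan} gives an isomorphism of algebras $H^\ast(A)\otimes\IR\cong H^\ast(\Gamma;\IR)$.

Second, the comparison map is injective in degree $m+1$ by Theorem~\ref{thm:MM}. In degrees $0$ and $1$ it is always injective.

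By Theorem~\ref{thm:sullivan}, every class in $H^n(\calS;\IR)$ is represented by a cochain of the form $\Phi\mapsto\int_{\Delta^n}a(W(c),W(b))$ with $a\in A\otimes\IR$. This is a polynomial in the values of $\Phi$, so it is bounded on $\calS(M)$. As all types of $\Gamma$ lie in $\calS(M)$, the comparison map is onto. It is multiplicative, and so it is an isomorphism of algebras.

It remains to give models for the listed spaces; see \cite[Sections 12 and 15]{FHT}.
\begin{itemize}
\item For $S^n$ with $n$ odd take $\Lambda(u)$ with $|u|=n$. For $n$ even take $\Lambda(u,w)$ with $dw=u^2$.
\item For $\IC P^k$ take $\Lambda(u,w)$ with $|u|=2$ and $dw=u^{k+1}$. For $\IC P^\infty$ omit $w$.
\item A simply connected homogeneous space of a compact Lie group can be written as $U/V$, with $U$ compact and simply connected and $V$ closed and connected. Its Cartan model has the form \eqref{eq:A}. The $u_i$ are polynomial generators of $H^\ast(BV;\IQ)$, and the $w_j$ are exterior generators of $H^\ast(U;\IQ)$, which have degree at least $3$.
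\item Tensor products of two-stage algebras are two-stage.\qedhere
\end{itemize}
\end{proof}

The corollary follows: $S^n$ gives $\bcd=n$ for every $n\ge2$, the space $\IC P^\infty$ gives $\bcd=\infty$, and the trivial group has $\bcd=0$.

\subsection{Central extensions}

\begin{proof}[Proof of Theorem B]
Let $\Gamma$ be the group constructed above for the model of $\IC P^k$. The cocycle $c$ of its structure is invariant and has rational values, and its class generates the algebra $H^\ast(\Gamma;\IR)$. As in \cite[Section 5]{EM}, we pass to the central extension
\[1\to\IQ\to G\to\Gamma\to1\]
classified by this class.

An epimorphism with amenable kernel induces an isomorphism in bounded cohomology \cite{Gromov}. Hence $H_b^\ast(G)\cong H^\ast_b(\Gamma)\cong H^\ast(\IC P^k;\IR)$.

The real cohomology of the group $\IQ$ is that of a circle. So the Lyndon--Hochschild--Serre spectral sequence has two rows, and its differential is multiplication by $\pm[c]$. Only $H^0(G;\IR)\cong\IR$ and, for finite $k$, $H^{2k+1}(G;\IR)\cong\IR$ survive. Since $H^\ast_b(G)$ is concentrated in even degrees, the comparison map vanishes in positive degrees.
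\end{proof}

For $k=1$ we have thus obtained a countable group $G$ with the following properties:
\begin{enumerate}
\item $H^2_b(G)\cong\IR$, and this space is spanned by the class of a quasimorphism,
\item $H^n_b(G)=0$ for all $n\ge3$, and
\item $H^3(G;\IR)\cong\IR$, and no non-zero class in it is bounded.
\end{enumerate}

\begin{rem}\label{rem:limits}
The two-stage hypothesis enters through Lemma~\ref{lem:product} and Proposition~\ref{prop:cross}, which concern only products of cocycles. For a general Sullivan algebra we do not know how to subdivide and glue without increasing the norm. So it remains open whether Theorem~A holds for all simply connected finite complexes.

A structured group can be enlarged at any stage, but each application of Proposition~\ref{prop:step} adds infinitely many generators. We do not know whether the groups in Theorem~A can be chosen finitely generated.
\qed
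\end{rem}

\end{document}
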